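\documentclass[11pt]{article}

\usepackage{amsmath, amssymb, amsthm, amsfonts}
\usepackage{cite}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\av}[1]{\langle #1 \rangle}
\DeclareMathOperator{\Var}{Var}

\numberwithin{equation}{section}

\begin{document}

\title{\bf On the planar isoperimetric problem with a competing
  non-local term: the sharp threshold for all exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
  This paper deals with planar sets of given area that minimize the
  sum of the perimeter and the repulsive energy with kernel
  $|x-y|^{-\alpha}$. We solve this problem for all masses and all
  $\alpha \in (0,2)$. Up to and including the mass at which one disk
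  has the same energy as two equal disks infinitely far apart, the
  disk is the only minimizer. Above that mass there is no minimizer.
  This was previously known for $\alpha \leq 0.034$ and for $\alpha =
  1$. We also compute the infimum of the energy for every mass, and we
  find the best constant in the interpolation inequality between area,
  perimeter and non-local energy. The proof rests on estimates for the
  covariogram of a connected set that do not involve $\alpha$.
\end{abstract}

\section{Introduction}

Among planar sets of a given area, the disk has the least perimeter.
It also has the largest self-interaction energy for any kernel that
decreases with distance. The two terms of the functional
\begin{align} \label{E}
  E(\Omega) := |\partial \Omega| + V(\Omega), \qquad
  V(\Omega) := \int_\Omega \int_\Omega \frac{dx \, dy}{|x-y|^\alpha},
  \qquad 0 < \alpha < 2,
\end{align}
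are therefore in competition. Here $\Omega \subset \R^2$ is a set of
finite perimeter $|\partial\Omega|$, and its area $|\Omega| = m$,
called the mass, is prescribed. The energy \eqref{E} is the planar
version of Gamow's liquid drop model. For its physical background we
refer to \cite{km1,cmt}.

A natural conjecture, which goes back to Choksi and Peletier \cite{cp}
in the Coulombic case, is that this competition never produces a new
shape. The disk should be optimal up to the mass $m_{c1}$ at which it
pays to split it into two equal distant disks, and beyond $m_{c1}$ the
infimum should not be attained.

Kn\"upfer and Muratov \cite{km1} proved for every $\alpha \in (0,2)$
that the minimizer is a disk for small masses and that there is none
for large masses. They established the full conjecture for
sufficiently small $\alpha$, and Muratov and Zaleski \cite{mz} showed
that $\alpha \leq 0.034$ is small enough. Frank and Nam \cite{fn}
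proved for all exponents that a minimizer exists when $m \leq m_{c1}$,
without identifying it. Very recently, Luo and Wei \cite{lw} settled
the case $\alpha = 1$, using conformal maps and moments of chord
lengths. For small and large masses in higher dimensions, see
\cite{km2,julin,luotto,bc,ffmmm,fkn}. There the sharp threshold is
known for small exponents \cite{bc}, for the three-dimensional Coulomb
kernel by the work of Chodosh and Gianocca \cite{cg}, and in three
dimensions for exponents close to the Coulombic one \cite{gz}.

In this paper we prove the conjecture in the plane for every $\alpha
\in (0,2)$. In fact, we show that a connected set other than a disk
always has more energy than a suitable collection of equal disks far
apart. The only properties of minimizers that we use are regularity
and connectedness.

The argument runs as follows. The non-local energy is a weighted
integral of the covariogram $\gamma_\Omega(r)$, the mean area of the
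overlap of $\Omega$ with its translates by the distance $r$. We bound
$\gamma_\Omega$ from below by a function of area and perimeter, with
equality for disks. The excess of $\gamma_\Omega$ over this bound is a
positive measure whose total mass is known. It remains to show that
this measure does not sit at too large distances, and this is where
connectedness enters. If the perimeter is at most $\sqrt 3$ times that
of the disk of the same area, we use a bound on the moment of inertia.
Otherwise we use a bound on the area of the parallel sets. In both
cases convexity in the exponent reduces the whole range of $\alpha$ to
the two endpoints $\alpha = 0$ and $\alpha = 2$.

The idea of subtracting a lower bound from the covariogram and
exploiting the mass of the remainder appears in \cite[Lemma 2.1]{lw},
with a piecewise linear lower bound and with the diameter controlling
the remainder. What allows us to reach all exponents, and sets
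arbitrarily close to a disk, is the combination of a lower bound that
is exact for disks with the two ways of using connectedness just
described. Other borrowed ideas are credited where they are used. Our
tools are two-dimensional, and we make no claim about higher
dimensions.

The paper is arranged as follows. Sec.~\ref{s:state} contains the
statements. In Sec.~\ref{s:prelim}, we carry out the computations
involving disks. In Secs.~\ref{s:cov} and \ref{s:inertia}, we prove
the bounds on the covariogram and on the moment of inertia. In
Secs.~\ref{s:small} and \ref{s:large}, we estimate the non-local
energy for small and large isoperimetric ratios, respectively. In
Sec.~\ref{s:final}, we deduce the main theorems.

\section{Statement of results}
\label{s:state}

From now on $\alpha \in (0,2)$ is arbitrary, and sets that differ by a
null set are identified. We call a set {\em regular} if it is bounded,
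open and connected, and its boundary is of class $C^2$. The boundary
then consists of finitely many disjoint Jordan curves. We need the
following known fact.

\begin{proposition}[{\cite[Proposition 2.1]{km1}}] \label{prp-basic}
  Every minimizer of $E$ with prescribed mass is a regular set.
\end{proposition}

By \cite[Sec.~3]{km1}, the energy of the disk of mass $m$ is
\begin{align} \label{f}
  f(m) := 2\sqrt{\pi m} + v_\alpha \Big( \frac m\pi \Big)^{\frac{4-\alpha}2},
  \qquad
  v_\alpha := V(B_1(0)) = \frac{2\pi^2 \Gamma(2-\alpha)}
  {\Gamma(2-\frac\alpha2)\,\Gamma(3-\frac\alpha2)}.
\end{align}
For $n \geq 1$, the equation $n f(m/n) = (n+1) f(m/(n+1))$ has the
solution
\begin{align} \label{mn}
  m^{(n)} := \pi \left( \frac{2\pi \, (\sqrt{n+1} - \sqrt n)}
    {v_\alpha \big( n^{\frac{\alpha-2}2} - (n+1)^{\frac{\alpha-2}2} \big)}
  \right)^{\frac 2{3-\alpha}}.
\end{align}
We put $m^{(0)} := 0$ and, in the notation of \cite{km1}, $m_{c1} :=
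m^{(1)}$. Our main result is the following.

\begin{theorem}[Complete characterization of minimizers] \label{thm-main}
  For every $\alpha \in (0,2)$:
  \begin{enumerate}
  \item[(i)] If $0 < m \leq m_{c1}$, then the disk of area $m$ is the
    unique minimizer of $E$, up to translations.
  \item[(ii)] If $m > m_{c1}$, then $E$ has no minimizer of mass $m$.
  \end{enumerate}
\end{theorem}

\noindent When there is no minimizer, one can still ask for the value
of the infimum $e(m) := \inf_{|\Omega| = m} E(\Omega)$. It was shown
in \cite{km1} to grow linearly in $m$. We determine it exactly.

\begin{theorem}[Minimal energy and optimal splitting] \label{thm-energy}
  For every $m > 0$,
  \begin{align} \label{em}
    e(m) = \min_{n \geq 1} \, n f(m/n),
  \end{align}
  and $n$ is optimal if and only if $m^{(n-1)} \leq m \leq m^{(n)}$.
  If $\Omega_1, \ldots, \Omega_k$ have positive masses that add up to
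  $m$, and $\sum_i E(\Omega_i) = e(m)$, then they are disks of equal
  size.
\end{theorem}

\noindent As a consequence, we obtain the best constant for sets in
the interpolation inequality of \cite[Sec.~5]{km1}.

\begin{theorem}[Sharp interpolation inequality] \label{thm-interp}
  Every set $\Omega \subset \R^2$ of finite perimeter with $0 <
  |\Omega| < \infty$ satisfies
  \begin{align} \label{interp}
    |\partial\Omega|^{2-\alpha} \, V(\Omega) \geq
    \frac{2^{2-\alpha} v_\alpha}{\pi} \, |\Omega|^{3-\alpha},
  \end{align}
  with equality if and only if $\Omega$ is a disk.
\end{theorem}

\noindent For $\alpha = 1$ these three theorems are due to Luo and Wei
\cite{lw}. In that case \eqref{interp} had been conjectured for convex
sets by Heinrich \cite{heinrich}.

All three results come from one geometric inequality. The {\em
  isoperimetric ratio} of a set of mass $m$ and perimeter $P$ is $p :=
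P / (2\sqrt{\pi m}) \geq 1$. Since $n$ equal disks have isoperimetric
ratio $\sqrt n$, it is natural to write
\begin{align} \label{p}
  p = (1-\lambda) \sqrt n + \lambda \sqrt{n+1}, \qquad
  n \in \{1,2,\ldots\}, \quad \lambda \in [0,1).
\end{align}

\begin{theorem}[Non-local energy of connected sets] \label{thm-key}
  Let $\Omega$ be a regular set of mass $m$ that is not a disk, and
  let $n$ and $\lambda$ be given by \eqref{p}. Then
  \begin{align} \label{key}
    V(\Omega) > v_\alpha \Big( \frac m\pi \Big)^{\frac{4-\alpha}2}
    \Big( (1-\lambda) \, n^{\frac{\alpha-2}2}
    + \lambda \, (n+1)^{\frac{\alpha-2}2} \Big).
  \end{align}
\end{theorem}

\noindent This inequality is invariant under dilations. It is proved
in Proposition \ref{prp-small} for $1 < p \leq \sqrt3$ and in
Proposition \ref{prp-large} for $p \geq \sqrt3$.

\section{Preliminaries}
\label{s:prelim}

We write $e_\theta = (\cos\theta, \sin\theta)$ and denote by
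$\av{\cdot}$ the mean of a periodic function. The rotationally
averaged covariogram of $\Omega$ is
\begin{align*}
  \gamma_\Omega(r) := \big\langle \, |\Omega \cap (\Omega + r e_\theta)|
  \, \big\rangle, \qquad r \geq 0.
\end{align*}
Passing to polar coordinates in $x-y$ gives, for every Borel function
$g \geq 0$,
\begin{align} \label{polar}
  \int_\Omega \int_\Omega g(|x-y|) \, dx \, dy
  = 2\pi \int_0^\infty g(r) \, \gamma_\Omega(r) \, r \, dr.
\end{align}
For a disk $B$ of perimeter $P$ one has $\gamma_B(r) = |B| -
\Psi(r,P)$, where
\begin{align} \label{Psi}
  \Psi(r,P) := \frac1\pi \int_0^r (P^2 - \pi^2 t^2)_+^{1/2} \, dt.
\end{align}
In particular, $\Psi(r,P) = P^2/(4\pi)$ for $r \geq P/\pi$.

Given $m > 0$ and $P \geq 2\sqrt{\pi m}$, let $p$, $n$, $\lambda$ be
as in \eqref{p}. Let $\gamma_j$ be $j$ times the covariogram of the
disk of area $m/j$, and set
\begin{align} \label{profiles}
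  b(r) := \big( m - \Psi(r,P) \big)_+, \qquad
  \gamma^* := (1-\lambda) \gamma_n + \lambda \gamma_{n+1}.
\end{align}
By \eqref{polar}, inequality \eqref{key} is equivalent to
\begin{align} \label{goal}
  \int_0^\infty \gamma_\Omega(r) \, r^{1-\alpha} \, dr >
  \int_0^\infty \gamma^*(r) \, r^{1-\alpha} \, dr.
\end{align}

To handle the endpoint $\alpha = 2$, we put $\Lambda(g) :=
-\int_0^\infty g'(r) \ln r \, dr$ for Lipschitz functions $g$ with
compact support in $[0,\infty)$. An integration by parts gives
\begin{align} \label{Lambda}
  \int_0^\infty (g_1 - g_2) \, \frac{dr}r = \Lambda(g_1) - \Lambda(g_2)
  \qquad \text{if } g_1(0) = g_2(0).
\end{align}
We also let $Z(p) := (1-\lambda) \ln \sqrt n + \lambda \ln
\sqrt{n+1}$. This is the piecewise linear interpolant of $\ln p$ at
the points $1, \sqrt2, \sqrt3, \ldots$

\begin{lemma} \label{lem-star}
  We have $\gamma^*(r) \geq b(r) \geq (m - Pr/\pi)_+$ for all $r \geq
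  0$, and
  \begin{align}
    2\pi \int_0^\infty \gamma^*(r) \, r \, dr
    &= m^2 \Big( \frac{1-\lambda}n + \frac\lambda{n+1} \Big) \leq m^2,
    \label{star0} \\
    \Lambda(\gamma^*)
    &= m \Big( \frac12 \ln \frac m\pi - Z(p) - \frac12 \Big).
    \label{starlog}
  \end{align}
\end{lemma}

\begin{proof}
  Let $P_j := 2\sqrt{\pi m j}$, so that $P = (1-\lambda) P_n + \lambda
  P_{n+1}$. If $r \geq P_1/\pi$, then $\Psi(r,P) \geq \Psi(r,P_1) = m$
  and $b(r) = 0$. If $r < P_1/\pi$, then $\Psi(r,\cdot)$ is concave on
  $[P_1,\infty)$. Since $m - \gamma_j(r) = j \Psi(r, P_j/j) \leq
  \Psi(r,P_j)$, we then get $m - \gamma^*(r) \leq \Psi(r,P)$. Hence
  $\gamma^* \geq b$. The lower bound on $b$ follows from $\Psi(r,P)
  \leq Pr/\pi$.

  Formula \eqref{star0} is \eqref{polar} with $g = 1$. Formula
  \eqref{starlog} follows from the fact that for a disk $B$ of radius
  $R$,
  \begin{align*}
    \Lambda(\gamma_B) = \int_0^{2R} \sqrt{4R^2 - r^2} \, \ln r \, dr
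    = \pi R^2 \Big( \ln R - \frac12 \Big). & \qedhere
  \end{align*}
\end{proof}

Next we show that nothing is gained by splitting into disks of
different sizes. Let
\begin{align*}
  e_*(m) := \min_{n \geq 1} \, n f(m/n).
\end{align*}
Since $n f(m/n) \geq 2\sqrt{\pi m n}$, this is locally a minimum of
finitely many continuous functions, so $e_*$ is continuous. The next
proof extends to all $\alpha$ the concavity argument given in
\cite[Lemma 3.2]{lw} for $\alpha = 1$.

\begin{lemma} \label{lem-disks}
  If $m_1, \ldots, m_k > 0$ add up to $m$, then $\sum_i f(m_i) \geq
  e_*(m)$, and equality forces $m_1 = \ldots = m_k$. Moreover, $e_*(m)
  = n f(m/n)$ if and only if $m^{(n-1)} \leq m \leq m^{(n)}$.
\end{lemma}

\begin{proof}
  Let $q := 2 - \alpha \in (0,2)$. For the first assertion it suffices
  to show that at a minimum of $\sum_i f(m_i)$ on the closed simplex
  all non-zero entries are equal. Write two entries as $\mu c^2$ and
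  $\mu s^2$, with $c \geq s \geq 0$ and $c^2 + s^2 = 1$. Up to
  positive factors depending on $\mu$, their perimeter is $w := c + s
  \in [1,\sqrt2]$ and their non-local energy is $G := c^{2+q} +
  s^{2+q}$. Unequal non-zero entries correspond to $1 < w < \sqrt 2$,
  so it is enough to prove that $G$ is strictly concave in $w$. With
  $c/s = e^{2\tau}$,
  \begin{align*}
    -\frac1{2+q} \frac{dG}{dw} = cs \, \frac{c^q - s^q}{c-s}
    = (2 \cosh 2\tau)^{-\frac{1+q}2} \, \frac{\sinh q\tau}{\sinh \tau}.
  \end{align*}
  The logarithmic derivative of the right-hand side is $q \coth q\tau
  - \coth\tau - (1+q) \tanh 2\tau$. It is negative for $\tau > 0$,
  because $q \coth q\tau \leq 2 \coth 2\tau = \coth\tau + \tanh\tau$.
  As $\tau$ decreases with $w$, the derivative $dG/dw$ is strictly
  decreasing.

  For the second assertion, note that $n f(m/n) \leq (n+1) f(m/(n+1))$
  if and only if $m \leq m^{(n)}$, with equality only at $m =
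  m^{(n)}$. The sequence $m^{(n)}$ is strictly increasing by the
  strict convexity of $x \mapsto x^{-q}$.
\end{proof}

\section{A lower bound for the covariogram}
\label{s:cov}

We now prove that, at fixed perimeter, the disk is the set that loses
the most area on average under a translation of any given length.

\begin{proposition} \label{prp-cov}
  Let $\Omega$ be a regular set of mass $m$ and perimeter $P$. Then
  \begin{align} \label{cov}
    m - \gamma_\Omega(r) \leq \Psi(r,P) \qquad \text{for all } r > 0.
  \end{align}
  In particular, $\gamma_\Omega \geq b$.
\end{proposition}

\noindent Integrating \eqref{cov} against $r^{-1-s}$, $0<s<1$, one
recovers the fact that disks maximize the fractional perimeter at
fixed perimeter. That theorem is due to Frank and Ivanisvili \cite{fi}
and to Lin, Yang, Yang, Yuan and Zhang \cite{lyyyz}, and the reduction
to chords by slicing is also used in \cite{lyyyz}. We need the bound
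for each $r$ separately, so we give a complete proof, starting with
convex sets.

\begin{lemma} \label{lem-convex}
  Let $K \subset \R^2$ be a compact convex set with non-empty interior
  and perimeter $P_K$. Then $|K| - \gamma_K(r) \leq \Psi(r,P_K)$ for
  all $r > 0$.
\end{lemma}

\begin{proof}
  Let $w(\theta)$ be the width of $K$ in the direction $e_\theta$. By
  Cauchy's formula, $\av{w} = P_K/\pi$. Let $\sigma_\theta(y)$ be the
  length of the chord $K \cap (\R e_\theta + y e_{\theta+\pi/2})$, and
  set
  \begin{align*}
    d(\theta) := \max_y \sigma_\theta(y), \qquad
    h_\theta(t) := |\{ y : \sigma_\theta(y) \geq t \}|.
  \end{align*}

  Let $0 < t < d(\theta)$. The set $\{\sigma_\theta \geq t\}$ is a
  closed interval of length $h = h_\theta(t)$, and the chords at its
  two ends contain segments of length $t$. In the frame $(e_\theta,
  e_{\theta+\pi/2})$, the parallelogram spanned by these segments has
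  diagonals $(t+s, h)$ and $(t-s, -h)$ for some $s \in \R$. We take
  their scalar products with $(\cos\beta, \sin\beta)$ and $(\cos\beta,
  -\sin\beta)$, respectively, and add. This gives
  \begin{align*}
    2 t \cos\beta + 2 h_\theta(t) \sin\beta \leq
    w(\theta+\beta) + w(\theta-\beta) \qquad \text{for all } \beta.
  \end{align*}
  Averaging in $\theta$ and then optimizing in $\beta$, we find that
  \begin{align} \label{circle}
    \av{t(\theta)}^2 + \av{h_\theta(t(\theta))}^2 \leq (P_K/\pi)^2
  \end{align}
  for every measurable choice of $t(\theta) \in (0,d(\theta))$.

  The next step is modeled on Bonnesen's refinement of the
  Brunn--Minkowski inequality \cite{bf}. Let $M(\theta) := \min\{r,
  d(\theta)\}$ and
  \begin{align*}
    S(\theta) := |K \setminus (K + r e_\theta)|
    = \int_\R \min\{\sigma_\theta(y), r\} \, dy
    = M(\theta) \int_0^1 h_\theta(\xi M(\theta)) \, d\xi.
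  \end{align*}
  By \eqref{circle} with $t(\theta) = \xi M(\theta)$,
  \begin{align*}
    \av{M} \av{S/M} \leq \av{M} \int_0^1
    \sqrt{(P_K/\pi)^2 - \xi^2 \av{M}^2} \, d\xi
    = \Psi(\av{M}, P_K) \leq \Psi(r,P_K).
  \end{align*}
  Finally, if $M(\theta) < M(\theta')$, then $d(\theta) < r$ and hence
  $S(\theta) = |K| \geq S(\theta')$. Thus $M$ and $S/M$ are oppositely
  ordered, and Chebyshev's integral inequality yields $|K| -
  \gamma_K(r) = \av{S} \leq \av{M} \av{S/M}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prp-cov}]
  Let $K$ be the closed convex hull of $\Omega$. Since $\Omega$ is
  connected, almost every line $\R e_\theta + y e_{\theta+\pi/2}$ that
  meets $K$ intersects $\Omega$ in a finite number $N_\theta(y) \geq
  1$ of intervals. By the formulas of Crofton and Cauchy,
  \begin{align*}
    \Big\langle \int_{\{\sigma_\theta > 0\}} (N_\theta(y) - 1) \, dy
    \Big\rangle = \frac{P - P_K}\pi.
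  \end{align*}
  In particular, $P_K \leq P$. If $r \geq P_K/\pi$, the isoperimetric
  inequality gives $m \leq P_K^2/(4\pi) = \Psi(r,P_K) \leq \Psi(r,P)$,
  and \eqref{cov} follows.

  Let $r < P_K/\pi$. Each interval $I$ on a line contributes at most
  $\min\{|I|,r\}$ to the length of $\Omega \setminus (\Omega + r
  e_\theta)$ on that line. The total is at most
  $\min\{\sigma_\theta(y), r\} + (N_\theta(y) - 1) r$. By Lemma
  \ref{lem-convex},
  \begin{align*}
    m - \gamma_\Omega(r) \leq \Psi(r,P_K) + \frac r\pi (P - P_K)
    \leq \Psi(r,P).
  \end{align*}
  The last step holds because the derivative of $\Psi(r,\cdot)$ is at
  least $r/\pi$ on $(\pi r, \infty)$.
\end{proof}

\section{An upper bound for the moment of inertia}
\label{s:inertia}

The following estimate limits how far apart the points of a connected
set can be on average. It is again an equality for disks. We write
\begin{align} \label{Q}
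  Q(a) := a + \frac{(1-a^2)(3-a)}8 = \frac{3 + 7a - 3a^2 + a^3}8.
\end{align}

\begin{proposition} \label{prp-inertia}
  Let $\Omega$ be a regular set with $|\partial\Omega| = 2\pi$ and
  $|\Omega| = \pi a$, where $\frac13 \leq a \leq 1$. Then
  \begin{align} \label{inertia}
    \int_\Omega \int_\Omega |x-y|^2 \, dx \, dy \leq \pi^2 a \, Q(a).
  \end{align}
\end{proposition}

We first treat sets without holes, using Fourier series in arc length
as in Hurwitz's proof of the isoperimetric inequality \cite{hurwitz}.

\begin{lemma} \label{lem-jordan}
  Let $D$ be the domain enclosed by a $C^2$ Jordan curve of length
  $2\pi$ whose barycenter with respect to arc length is the origin. If
  $|D| = \pi a$ with $\frac13 \leq a \leq 1$, then $\int_D |x|^2 \, dx
  \leq \frac\pi2 Q(a)$.
\end{lemma}

\begin{proof}
  Parametrize the curve counterclockwise by arc length and write it in
  complex notation as
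  \begin{align*}
    z(s) = \sum_{j \neq 0} \frac{t_j}j \, e^{ijs}, \qquad
    \sum_{j \neq 0} |t_j|^2 = 1, \qquad t_0 := 0.
  \end{align*}
  Set $T_2 := |t_2|^2 + |t_{-2}|^2$ and $T_3 := \sum_{|j| \geq 3}
  |t_j|^2$. Let $y := |z|^2$ and $u := \operatorname{Im}(\bar z z')$,
  with Fourier coefficients $\hat y_k$ and $\hat u_k$, and let $S :=
  \hat y_2 - \hat u_2$. The function $u$ is the scalar product of $z$
  with the outer normal. By the divergence theorem,
  \begin{align*}
    \av{u} = a, \qquad \int_D |x|^2 \, dx = \frac\pi2 \av{yu}.
  \end{align*}

  {\em Step 1: a bound with a remainder.} Since $\bar z z' = \frac12
  y' + iu$ and $|z'| = 1$, we have $y = u^2 + \frac14 y'^2$. With
  $\Var g := \av{g^2} - \av{g}^2$, this gives
  \begin{align*}
    \Var y + \Var u
    = \av{y} - a^2 + \sum_{k \neq 0} \Big( 1 - \frac{k^2}4 \Big) |\hat y_k|^2
    \leq \av{y} - a^2 + \frac32 |\hat y_1|^2.
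  \end{align*}
  Also $\Var(y-u) \geq 2|S|^2$. Therefore
  \begin{align*}
    \av{yu} &= a \av{y} + \tfrac12 \big( \Var y + \Var u - \Var(y-u) \big) \\
    &\leq \big( a + \tfrac12 \big) \av{y} - \tfrac12 a^2
    + \tfrac34 |\hat y_1|^2 - |S|^2.
  \end{align*}
  Here $\av{y} = \sum_{j \neq 0} |t_j|^2/j^2 \leq 1 - \frac34 T_2 -
  \frac89 T_3$. By the Cauchy--Schwarz inequality,
  \begin{align*}
    |\hat y_1|^2 \leq \Big( \sum_{j \geq 1}
    \frac{|t_{j+1} t_j| + |t_{-j-1} t_{-j}|}{(j+1) j} \Big)^2
    \leq \av{y} \sum_{|j| \geq 2} \frac{|t_j|^2}{j^2}
    \leq \frac{T_2}4 + \frac{T_3}9.
  \end{align*}
  Combining these bounds, we obtain
  \begin{align} \label{W}
    \av{yu} \leq a + \frac{1-a^2}2 - W, \qquad
    W := \frac{12a+3}{16} \, T_2 + \frac{32a+13}{36} \, T_3 + |S|^2.
  \end{align}
  It remains to show that $W \geq \vartheta (1-a^2)$, where $\vartheta
  := (1+a)/8$.

  {\em Step 2: control of $1-a^2$.} The second Fourier coefficients of
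  $y$, of $\bar z z'$ and of $|z'|^2 = 1$ give
  \begin{align*}
    \hat y_2 = \sum_j \frac{t_{j+2} \bar t_j}{j(j+2)}, \qquad
    \hat y_2 + \hat u_2 = \sum_j \frac{t_{j+2} \bar t_j}{j}, \qquad
    0 = \sum_j t_{j+2} \bar t_j,
  \end{align*}
  where the sums run over $j \neq 0, -2$. It follows that
  \begin{align*}
    -S = \sum_j \Big( \frac1{j+2} + \frac13 \Big) t_{j+2} \bar t_j.
  \end{align*}
  The factor in parentheses is $\frac43$ for $j = -1$ and has modulus
  at most $\frac23$ otherwise. Moreover, $\sum_{j \neq -1} |t_{j+2}
  t_j| \leq \sqrt{T_3}$ by the Cauchy--Schwarz inequality. Hence
  \begin{align} \label{t1}
    2 |t_1 t_{-1}| \leq \tfrac32 |S| + \sqrt{T_3}.
  \end{align}
  Next, $a = \sum_{j \neq 0} |t_j|^2/j$ implies $\big| |t_1|^2 -
  |t_{-1}|^2 \big| \leq a + \frac12 T_2 + \frac13 T_3$, so that
  \begin{align*}
    (1 - T_2 - T_3)^2 = (|t_1|^2 + |t_{-1}|^2)^2
    \leq \big( a + \tfrac12 T_2 + \tfrac13 T_3 \big)^2 + 4 |t_1 t_{-1}|^2.
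  \end{align*}
  We expand the squares, use $(\frac12 T_2 + \frac13 T_3)^2 \leq (T_2
  + T_3)^2$, and insert \eqref{t1}. The result is
  \begin{align} \label{1a2}
    1 - a^2 \leq (2+a) T_2 + \big( 2 + \tfrac23 a \big) T_3
    + \big( \tfrac32 |S| + \sqrt{T_3} \big)^2.
  \end{align}

  {\em Step 3: comparison of \eqref{W} and \eqref{1a2}.} On
  $[\frac13,1]$ we have
  \begin{gather*}
    \frac{12a+3}{16} - \vartheta (2+a) = \frac{6a - 1 - 2a^2}{16} > 0, \\
    c := \frac{32a+13}{36} - \vartheta \Big( 2 + \frac23 a \Big)
    = \frac{4 + 20a - 3a^2}{36} > 0.
  \end{gather*}
  Since $(\frac32 |S| + \sqrt{T_3})^2 \leq (\frac94 + \frac1c)(|S|^2 +
  c T_3)$, we get
  \begin{align*}
    W - \vartheta (1-a^2) \geq
    \Big( 1 - \vartheta \Big( \frac94 + \frac1c \Big) \Big)
    (|S|^2 + c T_3).
  \end{align*}
  The first factor has the sign of
  \begin{align*}
    (4 + 20a - 3a^2)(23 - 9a) - 144(1+a) = 27a^3 - 249a^2 + 280a - 52.
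  \end{align*}
  This polynomial is concave on $[\frac13,1]$, with the values
  $\frac{44}3$ and $6$ at the endpoints. So it is positive, and the
  proof is complete.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prp-inertia}]
  Let the outer boundary curve of $\Omega$ have length $2\pi\rho$ and
  barycenter at the origin, and let it enclose the domain $D$ of area
  $\pi \rho^2 a'$. The holes of $\Omega$ have total perimeter
  $2\pi(1-\rho)$. By the isoperimetric inequality, $a \leq a' \leq 1$
  and $\rho^2 a' \leq a + (1-\rho)^2$. The function $Q$ is concave on
  $[0,1]$ and $Q(0) > 0$, so $Q(a') \leq (a'/a) Q(a)$. Consequently,
  \begin{align*}
    \rho^4 Q(a') \leq \rho^2 \big( 1 + 3(1-\rho)^2 \big) Q(a) \leq Q(a),
  \end{align*}
  where the last step follows from $3\rho^2(1-\rho) \leq 1 + \rho$.
  Lemma \ref{lem-jordan}, applied to $\rho^{-1} D$, now gives
  $\int_\Omega |x|^2 \, dx \leq \frac\pi2 Q(a)$. The left-hand side of
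  \eqref{inertia} is at most $2|\Omega| \int_\Omega |x|^2 \, dx$, which
  proves the claim.
\end{proof}

\section{The non-local energy for small isoperimetric ratios}
\label{s:small}

In this section we prove the first half of Theorem \ref{thm-key}.

\begin{proposition}[Small isoperimetric ratio] \label{prp-small}
  Inequality \eqref{key} holds for every regular set with $1 < p \leq
  \sqrt3$.
\end{proposition}

We rescale so that $P = 2\pi$. Then $m = \pi a$ with $a = p^{-2} \in
[\frac13,1)$. Define $r_a \in (0,2]$ for $a \in (0,1]$ by
\begin{align} \label{ra}
  \pi a = \int_0^{r_a} \sqrt{4-r^2} \, dr
  = 2 \arcsin \frac{r_a}2 + \frac{r_a}2 \sqrt{4 - r_a^2}.
\end{align}
The function $b$ in \eqref{profiles} satisfies $-b'(r) = \sqrt{4-r^2}$
on $(0,r_a)$ and vanishes beyond $r_a$. The proposition will be
reduced to an inequality in the single variable $a$, involving
\begin{align}
  C(a) &:= \frac{a^2}3 - \frac{a Q(a)}{18}
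  + a \Big( \frac12 - \frac12 \ln a + Z(a^{-1/2}) \Big), \label{C} \\
  H(a) &:= \frac1\pi \int_0^{r_a} \Phi(r) \sqrt{4-r^2} \, dr, \qquad
  \Phi(r) := \ln r - \frac{r^2}3 + \frac{r^4}{36}. \label{H}
\end{align}

\begin{lemma} \label{lem-F}
  The function $F := C + H$ is positive on $[\frac13, 1)$.
\end{lemma}

\begin{proof}
  On $[\frac1{n+1}, \frac1n]$, for $n = 1,2$, we have
  \begin{align}
    C(a) &= \frac{41a^2 + 3a^3 - a^4 - 3a}{144}
    + \frac a2 \Big( 1 + \ln \frac na \Big)
    + c_n \big( \sqrt a - a \sqrt n \big), \label{Cexp} \\
    C''(a) &= \frac{82 + 18a - 12a^2}{144} - \frac1{2a}
    - \frac{c_n}{4a^{3/2}}, \label{C2}
  \end{align}
  where
  \begin{align*}
    c_1 = \frac{\ln \sqrt2}{\sqrt2 - 1} = 0.836702\ldots, \qquad
    c_2 = \frac{\ln \sqrt{3/2}}{\sqrt3 - \sqrt2} = 0.637850\ldots
  \end{align*}
  The first term in \eqref{C2} is less than $0.62$, so $C$ is concave
  on $[\frac12,1]$. The function $H$ is convex, because
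  \begin{align} \label{H2}
    H'(a) = \Phi(r_a), \qquad
    H''(a) = \frac{\pi \, (1 - r_a^2/3)^2}{r_a \sqrt{4 - r_a^2}}.
  \end{align}

  We will need two values of $H$ with $r_a \leq 1$. For $0 \leq r \leq
  1$,
  \begin{align} \label{taylor}
    0 \leq 2 - \frac{r^2}4 - \frac{r^4}{64} - \frac{r^6}{512}
    - \sqrt{4-r^2} \leq 4 \cdot 10^{-4} \, r^8.
  \end{align}
  Indeed, the omitted Taylor coefficients all have the same sign, so
  the upper bound only has to be checked at $r = 1$. Replacing the
  square root in \eqref{H} by this polynomial changes $H$ by less than
  $6 \cdot 10^{-6}$. The resulting integrals are
  \begin{align} \label{moments}
    \int_0^r t^j \Phi(t) \, dt = r^{j+1} \Big( \frac{\ln r}{j+1}
    - \frac1{(j+1)^2} - \frac{r^2}{3(j+3)} + \frac{r^4}{36(j+5)} \Big).
  \end{align}

  {\em The range $0.7 \leq a < 1$.} We have $C(1) = \frac79$, $H(1) =
  -\frac12 - \frac13 + \frac1{18} = -\frac79$ and $H'(1) = \ln 2 -
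  \frac89$. By the convexity of $H$,
  \begin{align*}
    F(a) \geq C(a) - \tfrac79 + \big( \tfrac89 - \ln 2 \big)(1-a).
  \end{align*}
  The right-hand side is concave and vanishes at $a = 1$. Since
  $C(0.7) = 0.71958\ldots$, its value at $a = 0.7$ exceeds $0.7195 -
  0.7191 > 0$. Hence it is positive on $[0.7,1)$.

  {\em The range $\frac12 \leq a \leq 0.7$.} Let $a_1 := \frac13 +
  \frac{\sqrt3}{2\pi} = 0.60899\ldots$, so that $r_{a_1} = 1$. Then
  $H'(a_1) = -\frac{11}{36}$, and \eqref{taylor} and \eqref{moments}
  give $H(a_1) > -0.6896$. Thus
  \begin{align*}
    F(a) > C(a) - 0.6896 - \tfrac{11}{36} (a - a_1).
  \end{align*}
  The right-hand side is concave. At $a = 0.7$ it exceeds $0.7195 -
  0.7175$. Since $C(\frac12) = 0.65950\ldots$, at $a = \frac12$ it
  exceeds $0.6595 - 0.6564$. So it is positive on the whole range.

  {\em The range $\frac13 \leq a \leq \frac12$.} Here $F$ is uniformly
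  convex. To see this, note from \eqref{ra} that $r_a/a$ is increasing
  and $r_{1/2} < 0.81$, so that $r_a \leq 1.62 \, a$. Also $\pi a \geq
  r_a \sqrt{4 - r_a^2}$. Therefore \eqref{H2} gives $a H''(a) \geq (1
  - r_a^2/3)^2 \geq 1 - 1.75 \, a^2$. The first term in \eqref{C2} is
  at least $0.6$ on this range, and so
  \begin{align*}
    a F''(a) \geq 0.5 + 0.6 \, a - 1.75 \, a^2 - 0.16 \, a^{-1/2}.
  \end{align*}
  The right-hand side is concave and exceeds $\frac18$ at both
  endpoints. Hence $F'' \geq \frac14$.

  Now let $a_2 = 0.345676\ldots$ be defined by $r_{a_2} = 0.55$. From
  \eqref{Cexp} and \eqref{H2}--\eqref{moments} we find, each with an
  error of less than $10^{-5}$,
  \begin{align*}
    C(a_2) &\approx 0.56702, & H(a_2) &\approx -0.56664, \\
    C'(a_2) &\approx 0.70042, & H'(a_2) &\approx -0.69613.
  \end{align*}
  So $F(a_2) > 3 \cdot 10^{-4}$ and $|F'(a_2)| < 5 \cdot 10^{-3}$. By
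  Taylor's formula, $F \geq F(a_2) - 2 F'(a_2)^2 > 0$ on
  $[\frac13,\frac12]$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prp-small}]
  By Proposition \ref{prp-cov} and Lemma \ref{lem-star}, the functions
  $\gamma_\Omega - b$ and $\gamma^* - b$ are non-negative. Consider
  their moments
  \begin{align*}
    M_s := \frac1\pi \int_0^\infty (\gamma_\Omega - b) \, r^{s+1} \, dr,
    \qquad
    M^*_s := \frac1\pi \int_0^\infty (\gamma^* - b) \, r^{s+1} \, dr.
  \end{align*}
  In view of \eqref{goal}, we must show that $M_{-\alpha} >
  M^*_{-\alpha}$.

  By \eqref{polar} and \eqref{star0}, we have $M_0 \geq M_0^*$. By
  \eqref{polar} and Proposition \ref{prp-inertia},
  \begin{align*}
    \frac1\pi \int_0^\infty \gamma_\Omega \, r \, dr = \frac{a^2}2, \qquad
    \frac1\pi \int_0^\infty \gamma_\Omega \, r^3 \, dr \leq \frac{a Q(a)}2.
  \end{align*}
  Integrating by parts in the terms that contain $b$, we get
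  \begin{align*}
    \frac23 M_0 - \frac19 M_2 \geq \frac{a^2}3 - \frac{a Q(a)}{18}
    - \frac1\pi \int_0^{r_a} \Big( \frac{r^2}3 - \frac{r^4}{36} \Big)
    \sqrt{4-r^2} \, dr.
  \end{align*}
  On the other hand, \eqref{Lambda} and \eqref{starlog} give
  \begin{align*}
    M^*_{-2} = a \Big( \frac12 \ln a - Z(p) - \frac12 \Big)
    - \frac1\pi \int_0^{r_a} \sqrt{4-r^2} \, \ln r \, dr.
  \end{align*}
  Subtracting and applying Lemma \ref{lem-F}, we obtain $\frac23 M_0 -
  \frac19 M_2 - M^*_{-2} \geq F(a) > 0$. In particular $M_0 > 0$, and
  hence $M_2 > 0$. Since $(M_0 - \frac13 M_2)^2 \geq 0$, it follows
  that
  \begin{align*}
    M_0^2 / M_2 \geq \tfrac23 M_0 - \tfrac19 M_2 > M^*_{-2}.
  \end{align*}
  Two applications of H\"older's inequality now yield
  \begin{align*}
    M_{-\alpha} \geq M_0^{1-\frac\alpha2}
    \Big( \frac{M_0^2}{M_2} \Big)^{\frac\alpha2}
    > (M_0^*)^{1-\frac\alpha2} (M^*_{-2})^{\frac\alpha2}
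    \geq M^*_{-\alpha}. & \qedhere
  \end{align*}
\end{proof}

\section{The non-local energy for large isoperimetric ratios}
\label{s:large}

For long and thin sets the moment of inertia is dominated by distant
pairs of points and says little about $V$. We use instead the fact
that the parallel sets $\Omega_t := \{ z :
\operatorname{dist}(z,\Omega) \leq t \}$ of a connected set are
smaller than those of several distant disks with the same total area
and perimeter.

\begin{proposition}[Large isoperimetric ratio] \label{prp-large}
  Inequality \eqref{key} holds for every regular set with $p \geq
  \sqrt3$.
\end{proposition}

The first lemma is classical, see \cite{nagy}. We include a short
derivation that covers sets with holes.

\begin{lemma} \label{lem-steiner}
  If $\Omega$ is a regular set of mass $m$ and perimeter $P$, then
  $|\Omega_t| \leq m + Pt + \pi t^2$ for all $t > 0$.
\end{lemma}

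\begin{proof}
  Let $\Omega$ have $h$ holes, and let $\chi$ denote the Euler
  characteristic. Blaschke's kinematic formula
  \cite[Chapter~7]{santalo} states that
  \begin{align*}
    \int_{\R^2} \chi \big( \overline\Omega \cap \overline{B_t(z)} \big) \, dz
    = m + Pt + (1-h) \pi t^2.
  \end{align*}
  For almost every $z$, the integrand is the number of components of
  the intersection minus the number of holes of $\Omega$ contained in
  $B_t(z)$. The first number is at least one on $\Omega_t$. A given
  hole lies in $B_t(z)$ only for $z$ in a set of area at most $\pi
  t^2$. Hence the integral is at least $|\Omega_t| - h \pi t^2$.
\end{proof}

For the rest of this section we rescale so that $P = \pi m$. Then $m =
4p^2/\pi \geq 12/\pi$. By Proposition \ref{prp-cov} and Lemma
\ref{lem-star}, the functions
\begin{align} \label{g}
  g(r) := \frac{\gamma_\Omega(r)}m - (1-r)_+, \qquad
  g^*(r) := \frac{\gamma^*(r)}m - (1-r)_+
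\end{align}
are non-negative. We estimate their contributions to \eqref{goal}
separately.

\begin{lemma} \label{lem-upper}
  If $p \geq \sqrt3$, then $\int_0^\infty g^*(r) \, r^{1-\alpha} \, dr
  < 0.052$.
\end{lemma}

\begin{proof}
  The integral is convex in $\alpha$, so it suffices to consider
  $\alpha = 2$ and $\alpha = 0$. We have $n \geq 3$, and therefore $h
  := \sqrt{n+1} - \sqrt n$ satisfies $h^2 \leq (2-\sqrt3)^2 < 0.072$.
  The standard error bound for linear interpolation on $[\sqrt n,
  \sqrt{n+1}]$, applied to $\ln p$ and to $p^{-2}$, gives
  \begin{align*}
    \ln p - Z(p) \leq \frac{h^2}{8n} < 0.003, \qquad
    p^2 \Big( \frac{1-\lambda}n + \frac\lambda{n+1} \Big)
    \leq 1 + \frac{3(n+1) h^2}{4n^2} < 1.024.
  \end{align*}
  Since $\Lambda((1-r)_+) = -1$, formulas
  \eqref{Lambda}--\eqref{starlog} now yield
  \begin{align*}
    \int_0^\infty g^* \, \frac{dr}r
    &= \frac12 + \ln \frac2\pi + \ln p - Z(p) < 0.0485 + 0.003, \\
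    \int_0^\infty g^* \, r \, dr
    &= \frac{2p^2}{\pi^2} \Big( \frac{1-\lambda}n + \frac\lambda{n+1} \Big)
    - \frac16 < 0.041. \qedhere
  \end{align*}
\end{proof}

\begin{lemma} \label{lem-lower}
  If $\Omega$ is regular and $p \geq \sqrt3$, then $\int_0^\infty g(r)
  \, r^{1-\alpha} \, dr > 0.052$.
\end{lemma}

\begin{proof}
  We use a truncated form of the decomposition of Fefferman and de la
  Llave \cite{fdl}. Let
  \begin{align*}
    \omega(s) := \frac{\gamma_{B_1(0)}(s)}\pi
    = 1 - \frac1\pi \int_0^s (4-t^2)_+^{1/2} \, dt, \qquad
    k(r) := 2 \int_0^1 \omega(ru) \, u \, du.
  \end{align*}
  Since $0 \leq \omega \leq 1$ and $\int_0^\infty \omega(s) \, s \, ds
  = \frac12$, we have
  \begin{align} \label{k}
    k(r) \leq \min\{1, r^{-2}\} \leq r^{-\alpha}.
  \end{align}

  Fix $u \in (0,1)$. Put $R := 1/u$, $t := R - \frac13$ and
  $\varphi(z) := |\Omega \cap B_R(z)|$. By \eqref{polar},
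  \begin{align} \label{phi2}
    \int_{\R^2} \varphi^2 \, dz
    = \int_\Omega \int_\Omega |B_R(x) \cap B_R(y)| \, dx \, dy
    = 2\pi^2 R^2 \int_0^\infty \omega(ru) \, \gamma_\Omega(r) \, r \, dr.
  \end{align}
  If $x + (r-t)_+ e_\theta \in \Omega$, then $x + r e_\theta \in
  \Omega_t$. Together with $\gamma_\Omega(s) \geq m(1-s)$, this gives
  \begin{align} \label{phi1}
    \int_{\Omega_t} \varphi \, dz
    &= \int_\Omega |\Omega_t \cap B_R(x)| \, dx
    \geq 2\pi \int_0^R \gamma_\Omega((r-t)_+) \, r \, dr \notag \\
    &\geq m \Big( \pi R^2 - 2\pi \int_t^R (r-t) \, r \, dr \Big)
    = \pi m R^2 \Big( 1 - \frac u9 + \frac{u^2}{81} \Big).
  \end{align}
  By Lemma \ref{lem-steiner}, and since $P = \pi m$, $m \geq 12/\pi$
  and $u^2 \leq u$,
  \begin{align} \label{phi0}
    \frac{|\Omega_t|}{m R^2}
    \leq u^2 + \pi u \Big( 1 - \frac u3 \Big)
    + \frac{\pi^2}{12} \Big( 1 - \frac u3 \Big)^2
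    \leq d_0 + d_1 u,
  \end{align}
  where $d_0 := 0.823$ and $d_1 := 2.638$.

  We insert \eqref{phi2}--\eqref{phi0} into the Cauchy--Schwarz
  inequality $(\int_{\Omega_t} \varphi)^2 \leq |\Omega_t| \int
  \varphi^2$, and use $(1 - \frac u9 + \frac{u^2}{81})^2 \geq 1 -
  \frac{2u}9 + \frac{u^2}{30}$. This yields
  \begin{align*}
    \frac2m \int_0^\infty \omega(ru) \, \gamma_\Omega(r) \, r \, dr
    \geq \frac{1 - \frac29 u + \frac1{30} u^2}{d_0 + d_1 u}.
  \end{align*}
  Now multiply by $u$ and integrate over $(0,1)$. The integrals $J_j
  := \int_0^1 u^j (d_0 + d_1 u)^{-1} du$ satisfy $d_1 J_0 = \ln(1 +
  d_1/d_0)$ and $d_1 J_j = \frac1j - d_0 J_{j-1}$. Hence $J_1 >
  0.2092$, $J_2 < 0.1243$ and $J_3 > 0.0875$, and we obtain
  \begin{align} \label{kgamma}
    \frac1m \int_0^\infty k(r) \, \gamma_\Omega(r) \, r \, dr
    \geq J_1 - \frac29 J_2 + \frac1{30} J_3 > 0.1844.
  \end{align}

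  It remains to subtract the contribution of $(1-r)_+$. On $[0,1]$ we
  have $\sqrt{4-s^2} \geq 2 - (2-\sqrt3) s^2$. Therefore $\omega(s)
  \leq 1 - \frac2\pi s + 0.03 \, s^3$ and $k(r) \leq 1 - \frac4{3\pi}
  r + 0.012 \, r^3$ there, so that
  \begin{align} \label{kb}
    \int_0^1 k(r) (1-r) \, r \, dr
    \leq \frac16 - \frac1{9\pi} + 0.0004 < 0.1318.
  \end{align}
  Since $g \geq 0$, it follows from \eqref{k}, \eqref{kgamma} and
  \eqref{kb} that
  \begin{align*}
    \int_0^\infty g \, r^{1-\alpha} \, dr
    \geq \int_0^\infty k \, g \, r \, dr
    > 0.1844 - 0.1318 > 0.052. & \qedhere
  \end{align*}
\end{proof}

\begin{proof}[Proof of Proposition \ref{prp-large}]
  By \eqref{g}, we have $\gamma_\Omega - \gamma^* = m(g - g^*)$. So
  Lemmas \ref{lem-upper} and \ref{lem-lower} give \eqref{goal}.
\end{proof}

\section{Complete characterization for all $\alpha$}
\label{s:final}

A regular set other than a disk has $p > 1$. Theorem \ref{thm-key}
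therefore follows from Propositions \ref{prp-small} and
\ref{prp-large}. Adding the perimeter $2\sqrt{\pi m} \, p$ to both
sides of \eqref{key} and using \eqref{p}, we see that
\begin{align} \label{strict}
  E(\Omega) > (1-\lambda) \, n f\Big( \frac mn \Big)
  + \lambda \, (n+1) f\Big( \frac m{n+1} \Big) \geq e_*(m)
\end{align}
for every regular set $\Omega$ of mass $m$ that is not a disk.

\begin{lemma} \label{lem-final}
  For every $m > 0$ we have $e(m) = e_*(m)$, and every minimizer of
  $E$ of mass $m$ is a disk.
\end{lemma}

\begin{proof}
  Sending $n$ disks of area $m/n$ away from each other shows that
  $e(m) \leq e_*(m)$. Conversely, let $\Omega$ be a bounded open set
  with smooth boundary. It has finitely many components $\Omega_i$,
  all of them regular. Each satisfies $E(\Omega_i) \geq
  e_*(|\Omega_i|)$, either by \eqref{strict} or because it is a disk.
  The kernel is positive, so Lemma \ref{lem-disks} gives
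  \begin{align*}
    E(\Omega) \geq \sum_i E(\Omega_i) \geq \sum_i e_*(|\Omega_i|)
    \geq e_*(|\Omega|).
  \end{align*}

  An arbitrary set of finite area and perimeter is the $L^1$-limit of
  bounded open sets with smooth boundary whose perimeters converge to
  its perimeter \cite[Chapter~13]{maggi}. The non-local energies
  converge as well, because the kernel belongs to $L^1(\R^2) +
  L^\infty(\R^2)$. Since $e_*$ is continuous, we conclude that $e(m)
  \geq e_*(m)$.

  Finally, a minimizer is regular by Proposition \ref{prp-basic} and
  has energy $e_*(m)$. By \eqref{strict} it is a disk.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
  By Lemma \ref{lem-final}, the disk is the only possible minimizer,
  and it is one exactly when $f(m) = e_*(m)$. By Lemma \ref{lem-disks},
  this happens if and only if $m \leq m^{(1)} = m_{c1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-energy}]
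  Formula \eqref{em} and the description of the optimal $n$ are
  contained in Lemmas \ref{lem-final} and \ref{lem-disks}. If $\sum_i
  E(\Omega_i) = e(m)$, then equality holds throughout in $\sum_i
  E(\Omega_i) \geq \sum_i e_*(|\Omega_i|) \geq e_*(m)$. So each
  $\Omega_i$ is a minimizer, and hence a disk. These disks have equal
  areas by Lemma \ref{lem-disks}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-interp}]
  We argue by dilation, as was done in \cite[Corollary 3.1]{lw} for
  $\alpha = 1$. Let $q := 2 - \alpha$, and let $\nu$ be the ratio of
  $V(\Omega)$ to the non-local energy of the disk of the same area.
  Both $p$ and $\nu$ are invariant under dilations, and \eqref{interp}
  states that $\nu \geq p^{-q}$. We have
  \begin{align*}
    E(\Omega) = 2\sqrt{\pi m} \, (p + \tau \nu), \qquad
    \tau := \frac{v_\alpha}{2\pi} \Big( \frac m\pi \Big)^{\frac{1+q}2}.
  \end{align*}
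  Dilate $\Omega$ so that $\tau = p^{1+q}/q$. Then \eqref{em} gives
  \begin{align*}
    p + \tau \nu \geq \min_{n \geq 1} \big( \sqrt n + \tau n^{-q/2} \big)
    \geq \min_{x > 0} \big( x + \tau x^{-q} \big) = p + \tau p^{-q},
  \end{align*}
  which is the desired inequality. If equality holds, then the dilated
  set is a minimizer of $E$, and so it is a disk by Lemma
  \ref{lem-final}. Conversely, a disk has $p = \nu = 1$.
\end{proof}

\end{document}
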